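\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\rt}{\mathsf{RT}}
\newcommand{\srt}{\mathsf{SRT}}
\newcommand{\coh}{\mathsf{COH}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\ch}{\mathsf{CH}}
\newcommand{\uh}{{\upharpoonright}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
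\newtheorem*{statement}{Statement}
\numberwithin{equation}{section}

\title{The reaping number can be $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The reaping number $\mathfrak r$ is the least size of a family containing a solution to every instance of the infinite pigeonhole principle, and $\mathfrak r_\sigma$ is the corresponding number for cohesiveness. We prove that $\mathfrak r=\aleph_\omega<\mathfrak r_\sigma$ is consistent relative to $\mathsf{ZFC}$. This answers the question of Vojt\'a\v{s} whether $\mathfrak r=\mathfrak r_\sigma$, and the question of Miller whether $\mathfrak r$ can have countable cofinality. In our model, $\aleph_\omega$ sets suffice to provide a homogeneous set for every stable coloring of pairs, but not for every coloring of pairs. This is the set-theoretic counterpart of the separation of $\mathsf{SRT}^2_2$ from $\mathsf{RT}^2_2$ by Monin and Patey. The proof uses a variant of the product of Silver forcing in which coordinates may be tied together by equations, and an extension of the Halpern--L\"auchli theorem to well-founded hierarchies of products.
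\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to separate stable Ramsey's theorem for pairs from the full theorem by counting how many sets are needed to solve all their instances. To do so, we build a model of set theory in which the reaping number is $\aleph_\omega$. This settles two problems on cardinal characteristics of the continuum, due to Vojt\'a\v{s}~\cite{Vojtas92} and Miller~\cite{Miller}, both more than thirty years old.

\subsection{Cardinal characteristics and Ramsey's theorem}

Many combinatorial theorems say that every \emph{instance} of some problem has a \emph{solution}. We shall be concerned with three of them. A coloring $f:[\omega]^2\to2$ is \emph{stable} when $f(\{x,y\})$ is eventually constant in $y$, for each $x$. A set $R$ \emph{splits} an infinite set $X\subseteq\omega$ when $X\cap R$ and $X\setminus R$ are both infinite.

\begin{statement}[Ramsey's theorem]
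$\rt^n_2$: for each $f:[\omega]^n\to2$, there is an infinite set $H$ such that $f$ is constant on $[H]^n$. Such a set is called \emph{homogeneous}.
\end{statement}

\begin{statement}[Stable Ramsey's theorem for pairs]
$\srt^2_2$: the restriction of $\rt^2_2$ to stable colorings.
\end{statement}

\begin{statement}[Cohesiveness]
$\coh$: for all $R_0,R_1,\ldots\subseteq\omega$, some infinite set is split by no $R_n$.
\end{statement}

Reverse mathematics compares such problems through the axioms needed to solve them. Set theory compares them through their norms~\cite{Vojtas93,Blass}. The \emph{norm} $\|\mathsf P\|$ of a problem $\mathsf P$ is the least size of a family containing a solution to every instance. The norms
$$
\rr=\|\rt^1_2\|\qquad\text{and}\qquad \rr_\sigma=\|\coh\|
$$
are the \emph{reaping number} and the \emph{$\sigma$-reaping number}. The \emph{dominating number} $\dd$ is the norm of the problem of finding a pointwise upper bound for a function in $\omega^\omega$. Blass~\cite{Blass} surveys these cardinals.

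Suppose that instances of $\mathsf Q$ can be translated into instances of $\mathsf P$, and that solutions can be translated back without looking at the instance. Then $\|\mathsf Q\|\leq\|\mathsf P\|$, however non-effective the translations are. For infinite norms, the same holds if $\mathsf P$ is used finitely many times in succession. A separation of norms rules out all such reductions at once. Since the norms above are all equal to $\aleph_1$ under the continuum hypothesis ($\ch$), a separation can only be a consistency result.

\subsection{The pigeonhole principle and cohesiveness}

Cholak, Jockusch and Slaman~\cite{CJS} decomposed $\rt^2_2$ into $\srt^2_2$ and $\coh$, and asked whether the stable part already implies the whole theorem. Chong, Slaman and Yang~\cite{CSY} gave a negative answer with a non-standard model, and Monin and Patey~\cite{MP} obtained one with an $\omega$-model.

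The decomposition has an exact analogue for norms:
$$
\|\srt^2_2\|=\max(\dd,\rr)\qquad\text{and}\qquad\|\rt^2_2\|=\max(\dd,\rr_\sigma).
$$
The first equality is easy (Lemma~\ref{lem:norms}), and the second can be found in~\cite[Section~3]{Blass}. As in reverse mathematics, the comparison of the two theorems thus leads to that of the pigeonhole principle with cohesiveness.

\begin{question}[Vojt\'a\v{s}~\cite{Vojtas92}]\label{q:vojtas}
Does $\zfc$ prove that $\rr=\rr_\sigma$?
\end{question}

The cardinal $\rr_\sigma$ has uncountable cofinality, so a positive answer would also settle the next question.

\begin{question}[Miller~\cite{Miller}]\label{q:miller}
Can $\rr$ have countable cofinality?
\end{question}

To our knowledge, both questions have remained open. Brendle~\cite{Brendle98} studied the constraints on a model of $\rr<\rr_\sigma$. Aubrey~\cite{Aubrey} proved that $\min(\dd,\rr)=\min(\dd,\rr_\sigma)$. Hence $\rr<\rr_\sigma$ implies $\dd\leq\rr$, and Question~\ref{q:vojtas} is equivalent to asking whether $\srt^2_2$ and $\rt^2_2$ provably have the same norm. Few classical characteristics are known to admit countable cofinality. The main examples are the covering number of the null ideal, by Shelah~\cite{Shelah}, and the almost disjointness number, by Brendle~\cite{Brendle03}.

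We answer both questions. Our ground model needs the following combinatorial object. A \emph{cofinal Kurepa family} on a set $S$ is a family $\Kcal$ of countable subsets of $S$ such that, for every countable $a\subseteq S$, some member of $\Kcal$ includes $a$, and $\{K\cap a:K\in\Kcal\}$ is countable. In the constructible universe $L$, every set carries such a family (Theorem~\ref{thm:kurepa}).

\begin{theorem}\label{thm:main}
Assume $\ch$, and let $\kappa\geq\aleph_2$ be a cardinal carrying a cofinal Kurepa family. There is a proper, $\omega^\omega$-bounding, $\aleph_2$-c.c.\ notion of forcing which forces $\dd=\aleph_1$, $\rr=\kappa$, and that $2^{\aleph_0}$ is the cardinal $\kappa^{\aleph_0}$ of the ground model.
\end{theorem}

No assumption is made on the cofinality of $\kappa$. Thus every uncountable cardinal of $L$ is the reaping number of some cardinal-preserving extension. The case $\kappa=\aleph_\omega$ gives the separation.

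\begin{theorem}\label{thm:separation}
If $\zfc$ is consistent, then so is $\zfc$ together with
$$
\|\srt^2_2\|=\rr=\aleph_\omega\qquad\text{and}\qquad\|\rt^2_2\|=\rr_\sigma=\aleph_{\omega+1}.
$$
\end{theorem}

Balcar and Simon~\cite{BS} showed that $\rr$ is the least $\pi$-character of a non-principal ultrafilter on $\omega$. Our model therefore also contains an ultrafilter whose $\pi$-character has countable cofinality. The method does not decide whether $\rr<\rr_\sigma$ is possible with $\rr$ regular, and it does not address the dual problem for the splitting number.

The forcing is a variant of the countable support product of Silver forcing. Its coordinates may depend on one another, as in the generalized iterations of Groszek and Jech~\cite{GJ} and Kanovei~\cite{Kanovei}. The difference is that any single dependency is permitted, and only infinite sets of dependencies are restricted. The combinatorial core is Theorem~\ref{thm:hl}, whose proof extends the quantifier-exchange argument of Halpern and L\"auchli~\cite{HL}.

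\begin{figure}[htbp]
\begin{center}
\begin{tikzpicture}[x=2.3cm,y=1.2cm]
\node (d) at (-2,0) {$\dd=\aleph_1$};
\node (r) at (0,0) {$\|\rt^1_2\|=\aleph_\omega$};
\node (s) at (-1,1) {$\|\srt^2_2\|=\aleph_\omega$};
\node (c) at (1,1) {$\|\coh\|=\aleph_{\omega+1}$};
\node (t) at (0,2) {$\|\rt^2_2\|=\aleph_{\omega+1}$};
\draw[thick,->] (t)--(s);
\draw[thick,->] (t)--(c);
\draw[thick,->] (s)--(d);
\draw[thick,->] (s)--(r);
\draw[thick,->] (c)--(r);
\end{tikzpicture}
\end{center}
\caption{The norms in the model of Theorem~\ref{thm:separation}. An arrow stands for an inequality $\geq$ provable in $\zfc$.}
\end{figure}

\subsection{Definitions and notation}

Finite sets count as countable. We write $s=^*t$ when $s$ and $t$ have finite symmetric difference, and we identify subsets of $\omega$ with their characteristic functions. A family of infinite subsets of $\omega$ is \emph{reaping} when no single set splits all its members. By closing families under finite changes, one sees that $\rr$ is the least size of a reaping family.

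In a notion of forcing, $q\leq p$ means that $q$ is the stronger condition. A forcing is \emph{$\omega^\omega$-bounding} when each function in $\omega^\omega$ of the extension is bounded by one of the ground model $V$. The letter $\theta$ denotes a sufficiently large regular cardinal.

Apart from the basic theory of proper forcing, the proofs of Theorems~\ref{thm:main} and~\ref{thm:separation} rely on only one result from the literature.

\begin{theorem}[{see Todorcevic~\cite[Section~7.6]{Todorcevic}}]\label{thm:kurepa}
If $V=L$, then every set carries a cofinal Kurepa family.
\end{theorem}

This also follows from the theorem of Juh\'asz, Nagy and Weiss~\cite{JNW} that $L$ has arbitrarily large regular, countably compact, locally countable spaces in which countable sets have countable closures. The compact open subsets of such a space form a cofinal Kurepa family, and such families restrict to subsets.

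\section{Background and sketch of the proof}\label{sect:sketch}

This section motivates the construction for $\kappa=\aleph_\omega$. The formal proof does not depend on it. We add a generic matrix $z\in2^{\kappa\times\omega}$ to a model of $\ch$, with two goals.
\begin{itemize}
\item[(A)] Any family of fewer than $\kappa$ infinite sets is split by a set read from one row of $z$.
\item[(B)] For every $A\subseteq\omega$, some infinite subset of $A$ or of its complement can be read from finitely many rows of $z$ and a real of the ground model.
\end{itemize}
Only $\kappa$ sets can be read from finitely many rows, so (A) and (B) give $\rr=\kappa$.

\subsection{Products of Silver forcing}

A condition in the countable support product of Silver forcing fixes countably many entries of $z$, and leaves infinitely many entries free in each row. Let
$$
R_\gamma(k)=z(\gamma,0)+\dots+z(\gamma,k)\pmod 2.
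$$
Flipping one free entry of row $\gamma$ flips almost all values of $R_\gamma$. By this well-known observation, $R_\gamma$ splits every infinite set read from the other rows, and (A) follows.

The same observation refutes (B). Given distinct rows $\gamma_0,\gamma_1,\dots$, the set
$$
A(x)=R_{\gamma_0}(x)+\dots+R_{\gamma_x}(x)\pmod2
$$
splits every infinite set read from finitely many rows.

\subsection{Equations and leaks}

To repair this example, we let a condition bind an entry to a function of finitely many free entries, and not only to a constant. For $x$ in a sparse set, an entry of the distant row $\gamma_x$ can then act as a check bit which ensures $A(x)=0$. Each row receives only finitely many check bits, so it keeps its Silver-like behavior.

However, information now leaks from some rows into others. Without a restriction on leaks, the sequence $(z(\gamma_n,0))_{n\in\omega}$ could be declared equal to any other row, and the usual proof of the chain condition breaks down. We therefore single out a family of \emph{closed} sets of rows, and allow only finitely many entries from outside a closed set to leak into it.

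There must be enough closed sets to prove the chain condition, and few enough to leave room for check bits. For instance, if every tail $\{\gamma_m:m\geq n\}$ were closed, the repair above would be forbidden. We arrange that the traces of the closed sets on any countable set form a countable family with no infinite decreasing sequence. Such a family can be described by a well-founded tree, which we call a hierarchy.

\subsection{Correcting an arbitrary set}

In general, $A(x)$ is an arbitrary function of finitely many entries. These may lie in several disjoint closed sets, and the check bits in each of them must then be chosen with almost no knowledge of the others. For finitely many independent sequences of rows, this amounts to finding a monochromatic product of somewhere dense sets, which is the Halpern--L\"auchli theorem. The word ``somewhere'' accounts for the finitely many rows in (B). Since closed sets can be nested to any countable depth, we need a version of this theorem for arbitrary hierarchies.

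\section{Forcing the value of the reaping number}

We first derive Theorem~\ref{thm:separation} from Theorem~\ref{thm:main}. The following facts are standard.

\begin{lemma}\label{lem:norms}
$\|\srt^2_2\|=\max(\dd,\rr)$ and $\rr_\sigma\leq\|\rt^2_2\|$.
\end{lemma}
\begin{proof}
Given $A\subseteq\omega$, color $\{x<y\}$ by $A(x)$. This coloring is stable, and its infinite homogeneous sets are included in $A$ or in its complement. Given an increasing $g\in\omega^\omega$, color $\{x<y\}$ by whether $y>g(x)$. This coloring is stable too, and if $H$ is infinite and homogeneous, then the second element of $H$ above $n$ exceeds $g(n)$. Hence $\|\srt^2_2\|\geq\max(\dd,\rr)$.

Conversely, take families witnessing $\|\rt^1_2\|=\rr$ and the value of $\dd$. For $X$ in the first and $g$ in the second, choose an infinite $H_{X,g}\subseteq X$ such that $y>g(x)$ for all $x<y$ in $H_{X,g}$. A stable coloring is constant on $[H_{X,g}]^2$ as soon as its limit is constant on $X$ and $g$ bounds its modulus of convergence.

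Finally, given $R_0,R_1,\dots$, color $\{x<y\}$ by whether $(R_n(x))_n$ is lexicographically smaller than $(R_n(y))_n$. Along an infinite homogeneous set these sequences are monotone, so each coordinate is eventually constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
By Theorem~\ref{thm:kurepa}, we can apply Theorem~\ref{thm:main} in $L$ with $\kappa=\aleph_\omega$. Cardinals are preserved, and the extension satisfies $\dd=\aleph_1$, $\rr=\aleph_\omega$ and $2^{\aleph_0}=\aleph_{\omega+1}$. There, any family of $\aleph_\omega$ infinite sets is a countable union of families of size less than $\rr$, each of which is split by a single set $R_n$. The family contains no solution to the instance $(R_n)_n$ of $\coh$. Thus $\rr_\sigma>\aleph_\omega$, and Lemma~\ref{lem:norms} gives the result.
\end{proof}

We turn to Theorem~\ref{thm:main}. From now on, assume $\ch$, and fix $\kappa\geq\aleph_2$ and a cofinal Kurepa family $\Kcal$ on $\kappa$.

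\subsection{Closed sets}

For each countable $s\subseteq\kappa$, choose $K(s)\in\Kcal$ including $s$. Choose also $E(s)\subseteq\kappa$ with $E(s)=^*s$, in such a way that $s=^*t$ implies $E(s)=E(t)$. This use of representatives is a classical device in the construction of infinitary J\'onsson algebras; see Galvin and Prikry~\cite{GP}.

\begin{definition}
A set $N\subseteq\kappa$ is \emph{closed} if $K(s)\cup E(s)\subseteq N$ for every countable $s\subseteq N$. For countable $a\subseteq\kappa$, let $\Tcal_a=\{N\cap a:N\text{ is closed}\}$.
\end{definition}

Every subset of $\kappa$ of size at most $\aleph_1$ is included in a closed set of size at most $\aleph_1$. Indeed, it suffices to close under $K$ and $E$ in $\omega_1$ steps, and by $\ch$ each step adds at most $\aleph_1$ elements.

\begin{lemma}\label{lem:traces}
The family $\Tcal_a$ is countable, contains $a$, is closed under intersections, and has no infinite strictly decreasing sequence.
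\end{lemma}
\begin{proof}
The set $\kappa$ is closed, and so is any intersection of closed sets. If $N$ is closed, then $N\cap a\subseteq K(N\cap a)\subseteq N$, so $N\cap a=K(N\cap a)\cap a$. Hence $\Tcal_a$ is countable.

Suppose that the sets $b_n=N_n\cap a$ are strictly decreasing, with each $N_n$ closed. Pick $\gamma_n\in b_n\setminus b_{n+1}$ and let $s_n=\{\gamma_m:m\geq n\}$. Since $s_n\subseteq N_n$, we have $E(s_0)=E(s_n)\subseteq N_n$ for all $n$. As $s_0$ is infinite, some $\gamma_n$ belongs to $E(s_0)$. Then $\gamma_n\in b_{n+1}$, a contradiction.
\end{proof}

\subsection{Hierarchies}

\begin{definition}
A \emph{hierarchy} on a non-empty countable set $a$ is a rooted tree with no infinite branch, whose leaves are the elements of $a$, and in which the children of every other node $u$ are listed without repetition as a finite or infinite sequence $u_0,u_1,\dots$ The \emph{cone} $e_u$ of a node $u$ is the set of leaves at or below $u$.
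\end{definition}

Each node $u$ has an ordinal rank $\rk(u)$, greater than the ranks of its children. When we consider the children $u_i$ for $i\leq n$, we ignore the indices for which $u_i$ does not exist.

\begin{lemma}\label{lem:hierarchy}
Every non-empty countable $a\subseteq\kappa$ has a hierarchy in which each member of $\Tcal_a$ is a finite union of cones.
\end{lemma}
\begin{proof}
Say that a hierarchy on $e\subseteq a$ is \emph{adapted} if $b'\cap e$ is a finite union of cones for every $b'\in\Tcal_a$. Any hierarchy on a singleton is adapted. Using Lemma~\ref{lem:traces}, we prove by induction on $b\in\Tcal_a$, ordered by inclusion, that every non-empty $e\subseteq b$ has an adapted hierarchy. The case $e=b=a$ is the lemma.

List as $b_0,b_1,\dots$ the members of $\Tcal_a$ properly included in $b$, together with the singletons included in $b$. Let $d_n=(e\cap b_n)\setminus\bigcup_{m<n}b_m$. The non-empty sets $d_n$ partition $e$, and each has an adapted hierarchy, either because it is a singleton or by the induction hypothesis. Join these hierarchies under a new root.

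Let $b'\in\Tcal_a$. If $b\subseteq b'$, then $b'\cap e$ is the cone of the root. Otherwise $b'\cap b=b_n$ for some $n$. Then $b'\cap e=\bigcup_{m\leq n}(b'\cap d_m)$, which is a finite union of cones.
\end{proof}

\subsection{Largeness}\label{sect:large}

In this subsection, fix a hierarchy on a set $a$. Let $\Sigma$ be the set of finite subsets of $\omega$, and let $\Sigma_n$ be the set of subsets of $\{0,\dots,n-1\}$. A \emph{stem} is a finite partial function from $a$ to $\Sigma$. For a leaf $\gamma$, we identify $\Sigma^{\{\gamma\}}$ with $\Sigma$.

\begin{definition}
Let $\sigma$ be a stem and $n\in\omega$. Put $I^{\sigma,n}_\gamma=\{\sigma(\gamma)\}$ if $\gamma\in\dom\sigma$, and $I^{\sigma,n}_\gamma=\Sigma_n$ otherwise. We define when a set $B\subseteq\Sigma^{e_u}$ is \emph{$(\sigma,n)$-large at $u$}, by induction on the rank of $u$.
\begin{itemize}
\item[(1)] If $u$ is a leaf $\gamma$, this means that $I^{\sigma,n}_\gamma\subseteq B$.
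\item[(2)] Otherwise, this means that there are sets $B_i$, $(\sigma,n)$-large at $u_i$ for $i\leq n$, such that every element of $\prod_{i\leq n}B_i$ extends to an element of $B$. We call $(B_i)_{i\leq n}$ a \emph{$(\sigma,n)$-witness} for $B$.
\end{itemize}
We omit the node when it is clear from the context. For subsets of $\Sigma^a$, it is the root by default.
\end{definition}

The following properties are immediate by induction. Large sets are non-empty, supersets of large sets are large, and $\Sigma^{e_u}$ is always large. Largeness at $u$ depends on $\sigma$ only through $\sigma\uh e_u$. If $m\geq n$, then $(\sigma,m)$-large sets are $(\sigma,n)$-large, and truncating a $(\sigma,m)$-witness gives a $(\sigma,n)$-witness.

\begin{theorem}\label{thm:hl}
For every $f:\Sigma^a\to2$, there are a stem $\sigma$ and $i<2$ such that $f^{-1}(i)$ is $(\sigma,n)$-large for every $n$.
\end{theorem}

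The induction requires a stronger statement, with several nodes and an auxiliary parameter. A \emph{forest} is a finite set $\Fcal$ of nodes with pairwise disjoint cones, and $e_\Fcal$ is the union of these cones. A \emph{box} over $\Fcal$ is a subset of $\Sigma^{e_\Fcal}$ of the form $\prod_{u\in\Fcal}B_u$. It is \emph{$(\sigma,n)$-large} if each $B_u$ is $(\sigma,n)$-large at $u$. A \emph{graded order} is a partial order $\Ab$ with a sequence of subsets $\Ab_0\supseteq\Ab_1\supseteq\cdots$.

\begin{lemma}\label{lem:exchange}
Let $\Fcal$ be a forest, $\Ab$ a graded order, and $\varphi$ a relation on $\Sigma^{e_\Fcal}\times\Ab$ such that $\varphi(t,\alpha)$ and $\beta\leq\alpha$ imply $\varphi(t,\beta)$. Then \textup{(H)} implies \textup{(C)}.
\begin{itemize}
\item[(H)] For all $\sigma$ and $n$ there is an $m$ such that, for every $(\sigma,m)$-large box $B$ and every $\alpha\in\Ab_m$, there are $t\in B$ and $\beta\leq\alpha$ in $\Ab_n$ with $\varphi(t,\beta)$.
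\item[(C)] For all $\sigma$ and $n$ there is an $m$ such that, for every $(\sigma,m)$-large box $B$ and every $\alpha\in\Ab_m$, there are a $(\sigma,n)$-large box $B'\subseteq B$ and $\beta\leq\alpha$ in $\Ab_n$ with $\varphi(t,\beta)$ for all $t\in B'$.
\end{itemize}
\end{lemma}
\begin{proof}
In both statements, $m$ may be replaced by any larger number. We argue by induction on the natural sum of the ordinals $\omega^{\rk(u)}$ for $u\in\Fcal$, for all $\Ab$ and $\varphi$ at once. This sum decreases when a node is removed, or is replaced by finitely many of its children.

\smallskip
\emph{Case 1}: every node of $\Fcal$ is a leaf. This includes the empty forest. Fix $\sigma$ and $n$, and let $t_1,\dots,t_k$ list the finite box $B'=\prod_{\gamma\in\Fcal}I^{\sigma,n}_\gamma$. Each $t_j$ is a stem, and $\{t_j\}$ is a $(t_j,m)$-large box for every $m$. Put $m_k=n$ and, going downward, let $m_{j-1}\geq m_j$ be given by (H) for $t_j$ and $m_j$.

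Every $(\sigma,m_0)$-large box includes $B'$. From $\alpha\in\Ab_{m_0}$ we successively obtain $\alpha\geq\beta_1\geq\dots\geq\beta_k$ with $\beta_j\in\Ab_{m_j}$ and $\varphi(t_j,\beta_j)$. Then $B'$ and $\beta_k$ satisfy (C).

\smallskip
\emph{Case 2}: some $u\in\Fcal$ is not a leaf. Let $\Fcal'=\Fcal\setminus\{u\}$, and write the elements of $\Sigma^{e_\Fcal}$ as $t\cup w$, with $t\in\Sigma^{e_{\Fcal'}}$ and $w\in\Sigma^{e_u}$.

\smallskip
\emph{Claim}: for all $\sigma$ and $n$ there is an $m$ with the following property. If $B$ is a $(\sigma,m)$-large box over $\Fcal'$, $C$ is $(\sigma,m)$-large at $u$, and $\alpha\in\Ab_m$, then there are $t\in B$ and $\beta\leq\alpha$ in $\Ab_n$ such that $\{w\in C:\varphi(t\cup w,\beta)\}$ is $(\sigma,n)$-large.

\smallskip
Fix $\sigma$ and $n$, and let $\Fcal''=\Fcal'\cup\{u_i:i\leq n\}$. Let $\Ab'$ consist of the triples $(\alpha,C,D)$ where $\alpha\in\Ab$, $C\subseteq\Sigma^{e_u}$, and $D$ is a box over $\{u_i:i\leq n\}$. Triples with the same $C$ and $D$ are ordered by their first coordinate, and other triples are incomparable. For $m\geq n$, put $(\alpha,C,D)$ in $\Ab'_m$ if $\alpha\in\Ab_m$ and $C$ has a $(\sigma,m)$-witness $(C_i)_{i\leq m}$ with $D=\prod_{i\leq n}C_i$. For $m<n$, let $\Ab'_m=\Ab'_n$. Define a relation on $\Sigma^{e_{\Fcal''}}\times\Ab'$ by
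$$
\psi(t\cup y,(\alpha,C,D))\iff y\notin D\ \text{ or }\ (\exists w\in C)\,[\,y\subseteq w\text{ and }\varphi(t\cup w,\alpha)\,].
$$
It is preserved when the triple decreases.

Let us check (H) for $\psi$. Fix a stem $\tau$ and a number $k$, which we may assume to be at least $n$. Let $\tau'$ be the stem agreeing with $\tau$ on $e_{\Fcal''}$ and with $\sigma$ elsewhere. Let $m\geq k$ be given by (H) for $\varphi$, $\tau'$ and $k$. Consider a $(\tau,m)$-large box $B\times Y$ over $\Fcal''$, where $Y=\prod_{i\leq n}Y_i$, and a triple $(\alpha,C,D)\in\Ab'_m$ with witness $(C_i)_{i\leq m}$.

If $Y\not\subseteq D$, then any $t\in B$ and $y\in Y\setminus D$ satisfy $\psi$ with the same triple. If $Y\subseteq D$, let $C^*$ be the set of elements of $C$ extending an element of $Y$. The sequence $Y_0,\dots,Y_n,C_{n+1},\dots,C_m$ is a $(\tau',m)$-witness for $C^*$. Thus $B\times C^*$ is a $(\tau',m)$-large box over $\Fcal$, and there are $t\in B$, $w\in C^*$ and $\beta\leq\alpha$ in $\Ab_k$ with $\varphi(t\cup w,\beta)$. Let $y\in Y$ be the restriction of $w$. Then $(\beta,C,D)\in\Ab'_k$ and $\psi(t\cup y,(\beta,C,D))$ holds. This proves (H).

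By the induction hypothesis for $\Fcal''$, the relation $\psi$ satisfies (C). Let $m\geq n$ be the number it gives for $\sigma$ and $n$. Given $B$, $C$ and $\alpha$ as in the claim, choose a $(\sigma,m)$-witness $(C_i)_{i\leq m}$ for $C$, and let $D=\prod_{i\leq n}C_i$. Apply (C) to $B\times D$ and $(\alpha,C,D)$. We obtain a $(\sigma,n)$-large box $B'\times Y\subseteq B\times D$ and $\beta\leq\alpha$ in $\Ab_n$ such that $\psi$ holds on $B'\times Y$ with $(\beta,C,D)$. Pick any $t\in B'$. Since $Y\subseteq D$, every element of $Y$ extends to some $w\in C$ with $\varphi(t\cup w,\beta)$. This proves the claim.

\smallskip
We now prove (C) for $\varphi$ and a fixed stem $\sigma$. Let $\Ab''$ consist of the pairs $(\alpha,C)$ with $\alpha\in\Ab$ and $C\subseteq\Sigma^{e_u}$, ordered coordinatewise by $\leq$ and $\subseteq$. Put $(\alpha,C)$ in $\Ab''_m$ if $\alpha\in\Ab_m$ and $C$ is $(\sigma,m)$-large. Define a relation on $\Sigma^{e_{\Fcal'}}\times\Ab''$ by
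$$
\chi(t,(\alpha,C))\iff(\forall w\in C)\,\varphi(t\cup w,\alpha).
$$
It is preserved when the pair decreases. For any stem $\tau$, the claim applied to $(\tau\uh e_{\Fcal'})\cup(\sigma\uh e_u)$ is the instance of (H) for $\chi$ and $\tau$. By the induction hypothesis for $\Fcal'$, the relation $\chi$ satisfies (C). For the stem $\sigma$, this is exactly (C) for $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hl}]
Suppose that no stem works for $i=0$. Then for every $\sigma$ there is an $m$ such that all $(\sigma,m)$-large sets meet $f^{-1}(1)$. This is (H) for the forest consisting of the root, the one-point order with $\Ab_m=\Ab$ for all $m$, and the relation $f(t)=1$. Applying (C) to the box $\Sigma^a$ shows that $f^{-1}(1)$ is $(\emptyset,n)$-large for every $n$.
\end{proof}

We shall use largeness through the next lemma. A node is \emph{$n$-visible} if the path leading to it from the root only passes to children of index at most $n$. Each node is $n$-visible for all large $n$. By K\"onig's lemma, the set $a_n$ of $n$-visible leaves is finite.

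\begin{lemma}\label{lem:selector}
If $B\subseteq\Sigma^a$ is $(\sigma,n)$-large, then there is a map $g:\prod_{\gamma\in a_n}I^{\sigma,n}_\gamma\to B$ such that
\begin{itemize}
\item[(1)] $g(s)$ extends $s$;
\item[(2)] for every $n$-visible node $u$, the restriction $g(s)\uh e_u$ depends only on $s\uh e_u$.
\end{itemize}
\end{lemma}
\begin{proof}
We prove the corresponding statement below each $n$-visible node $u$, by induction on the rank. At a leaf, take the identity. Otherwise, let $(B_i)_{i\leq n}$ be a witness for $B$, and let $g_i$ be the map obtained for $B_i$. Take for $g(s)$ any element of $B$ extending $\bigcup_{i\leq n}g_i(s\uh e_{u_i})$.
\end{proof}

\subsection{$\Pb$-forcing}

A \emph{variable} is an element of $\kappa\times\omega$, and \emph{row $\gamma$} is $\{\gamma\}\times\omega$. A \emph{term} is a function $h:2^{\kappa\times\omega}\to2$ which depends on finitely many variables. We write $\var(h)$ for the least set of variables on which $h$ depends, and we code $h$ by its finite truth table.

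A \emph{system} is a function $p$ from a countable set of variables to terms, such that $\var(p(v))$ is disjoint from $\dom p$ for all $v\in\dom p$. The variables in $\dom p$ are \emph{bound}, and the others are \emph{free}. Let
$$
[p]=\{z\in2^{\kappa\times\omega}:z(v)=p(v)(z)\text{ for all }v\in\dom p\}.
$$
Each assignment of the free variables extends to exactly one element of $[p]$, so $p$ is determined by $\dom p$ and $[p]$. A variable \emph{occurs} in $p$ if it is bound or belongs to some $\var(p(v))$. The \emph{support} of $p$ is the countable set of rows containing such a variable.

\begin{definition}
A \emph{target} is a pair $W_\gamma=(\{\gamma\},\emptyset)$ with $\gamma<\kappa$, or a pair $W_N=(N,N)$ with $N$ closed. The set of \emph{leaks} of a system $p$ into a target $W=(b,b')$ is
$$
L_p(W)=\bigcup\{\var(p(v)):v\in\dom p\cap(b\times\omega)\}\setminus(b'\times\omega).
$$
We say that $p$ \emph{seals} $W$ if $L_p(W)=\emptyset$.
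\end{definition}

\begin{definition}
A \emph{$\Pb$-condition} is a system $p$ such that
\begin{itemize}
\item[(1)] every row has infinitely many free variables;
\item[(2)] $L_p(W)$ is finite for every target $W$.
\end{itemize}
We let $q\leq p$ if $\dom q\supseteq\dom p$ and $[q]\subseteq[p]$.
\end{definition}

Extensions are best described by substitution. A condition $r$ is a \emph{substitution for $p$} if all variables occurring in $r$ are free in $p$, and every row has infinitely many variables which are free in both $p$ and $r$. We then let $p*r$ be the system obtained by replacing each $v\in\dom r$ with $r(v)$ in the terms of $p$, and adjoining $r$. Thus
$$
\dom(p*r)=\dom p\cup\dom r\qquad\text{and}\qquad[p*r]=[p]\cap[r].
$$
Any assignment of constants to finitely many free variables of $p$ is a substitution for $p$.

\begin{lemma}\label{lem:substitution}
Let $p$ be a condition. If $r$ is a substitution for $p$, then $p*r$ is a condition extending $p$, and for every target $W$,
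\begin{equation}\label{eq:leaks}
L_{p*r}(W)\subseteq L_r(W)\cup\bigl(L_p(W)\setminus\dom r\bigr)\cup\bigcup_{v\in L_p(W)\cap\dom r}\var(r(v)).
\end{equation}
Conversely, every $q\leq p$ is of this form.
\end{lemma}
\begin{proof}
Let $W=(b,b')$, and note that $b'\subseteq b$. The terms which $p$ attaches to $b\times\omega$ use only variables in $(b'\times\omega)\cup L_p(W)$. The terms which $r$ attaches to $b\times\omega$, and in particular to $b'\times\omega$, use only variables in $(b'\times\omega)\cup L_r(W)$. This gives~\eqref{eq:leaks}, whose right-hand side is finite.

If $q\leq p$, then the restriction $r$ of $q$ to $\dom q\setminus\dom p$ is a substitution for $p$. The systems $q$ and $p*r$ have the same free variables and $[q]\subseteq[p*r]$, so they are equal.
\end{proof}

By~\eqref{eq:leaks}, a condition can be extended to seal any finitely many targets, by assigning $0$ to all its leaks into them.

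For every variable $v$, the conditions binding $v$ to a constant are dense. A generic filter $G$ therefore determines some $z_G\in2^{\kappa\times\omega}$. It satisfies every equation of every $p\in G$, since some extension of $p$ in $G$ binds all the variables of that equation to constants. Likewise, if $F$ is a finite set of free variables of $p$, then $\{p*s:s\in2^F\}$ is predense below $p$.

\subsection{Fusion}

The fusion argument follows the one for Silver forcing, with the additional task of keeping all sets of leaks finite. This is possible because only countably many targets matter.

\begin{lemma}\label{lem:fusion}
Let $M\prec H(\theta)$ be countable, with $\Pb\in M$, and let $p\in\Pb\cap M$. There is $q\leq p$ with the following property. For every dense open $D\in M$, there is a finite set $F$ of free variables of $q$ such that $q*s$ extends a member of $D\cap M$ for every $s\in2^F$.
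\end{lemma}
\begin{proof}
Let $a=M\cap\kappa$, so that conditions in $M$ have their support in $a$. List the dense open sets in $M$ as $(D_n)_n$, the variables of $a\times\omega$ as $(v_n)_n$, and the elements of $a$, each infinitely often, as $(\gamma_n)_n$. For a system supported in $a$, the leaks into $W_N$ depend only on $N\cap a$, and there are no leaks into $W_\gamma$ when $\gamma\notin a$. By Lemma~\ref{lem:traces}, there is thus a sequence of targets $(W^n)_n$ on which it suffices to check the finiteness of leaks for such systems. These targets need not belong to $M$.

We build $p=p_0\geq p_1\geq\cdots$ in $M$, and finite sets $F_0\subseteq F_1\subseteq\cdots\subseteq a\times\omega$ of variables which will never be bound. Given $p_n$, choose a finite set $F_n$ of free variables of $p_n$, including the previous one, which contains
\begin{itemize}
\item a new variable in row $\gamma_n$;
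\item the variable $v_n$ if it is free in $p_n$, and all of $\var(p_n(v_n))$ otherwise;
\item all of $L_{p_n}(W^n)$.
\end{itemize}

We next find a substitution $r\in M$ for $p_n$, in which no variable of $F_n$ occurs, such that $p_n*r*s\in D_n$ for all $s\in2^{F_n}$. Start with the empty substitution, and treat the assignments $s$ one at a time. If $r$ is the current substitution, then by elementarity and Lemma~\ref{lem:substitution} there is a substitution $r'\in M$ with $(p_n*r*s)*r'\in D_n$. No variable of $F_n$ occurs in $r'$, since these are bound in $p_n*r*s$. Replace $r$ with $r*r'$. This takes care of $s$, and the earlier assignments remain taken care of because $D_n$ is open.

Finally, extend $r$ by assigning $0$ to its leaks into $W^0,\dots,W^n$. These finitely many variables occur in $r$, so they are free in $p_n$ and lie outside $F_n$. The resulting $r$ is still in $M$, and it seals $W^0,\dots,W^n$. Let $p_{n+1}=p_n*r$. By~\eqref{eq:leaks} and induction on $n$,
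\begin{equation}\label{eq:frozen}
L_{p_n}(W^j)\subseteq F_j\qquad\text{whenever }n\geq j.
\end{equation}

Each variable $v_n$ either stays free forever, or is bound in $p_n$ to a term in the variables of $F_n$, and this term never changes afterwards. Let $q$ be the system with domain $\bigcup_n\dom p_n$ given by these final terms. Its free variables in $a\times\omega$ are those of $\bigcup_nF_n$, and $L_q(W^j)\subseteq F_j$ by~\eqref{eq:frozen}. Hence $q$ is a condition.

To see that $q\leq p_n$, consider an equation of $p_n$. For large $m$, each of its finitely many variables is either free in both $p_m$ and $q$, or bound to the same term in both. Since the equation holds on $[p_m]$, it holds on $[q]$. Therefore $q*s\leq p_{n+1}*s\in D_n\cap M$ for all $s\in2^{F_n}$.
\end{proof}

\begin{lemma}\label{lem:reading}
The forcing $\Pb$ is proper and $\omega^\omega$-bounding. Moreover, if $\dot A$ is a name for a subset of $\omega$, then every condition has an extension $q$ for which there are terms $(h_x)_{x\in\omega}$ in the free variables of $q$ such that $q$ forces $\dot A(x)=h_x(z_G)$ for all $x$.
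\end{lemma}
\begin{proof}
The condition $q$ of Lemma~\ref{lem:fusion} is $M$-generic, so $\Pb$ is proper. If $\dot f\in M$ is a name for an element of $\omega^\omega$, then for each $x$ there is a finite set $F$ of free variables such that every $q*s$ with $s\in2^F$ decides $\dot f(x)$. Both remaining assertions follow.
\end{proof}

\subsection{Amalgamation}

Let $N$ be closed. If $p$ seals $W_N$, then the restriction $p_N$ of $p$ to $N\times\omega$ is a condition supported in $N$.

\begin{lemma}\label{lem:amalgamation}
Suppose that $p$ seals $W_N$, and let $q$ be a condition supported in $N$.
\begin{itemize}
\item[(1)] If $p\leq q$, then $p_N\leq q$.
\item[(2)] If $q\leq p_N$, then there is a substitution $r$ for $p$, supported in $N$, such that $p*r\leq q$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) We have $\dom q\subseteq\dom p_N$. Each element of $[p_N]$ agrees on $N\times\omega$ with an element of $[p]$, and membership in $[q]$ depends only on the values on $N\times\omega$.

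(2) By Lemma~\ref{lem:substitution}, $q=p_N*r$ for a restriction $r$ of $q$. The conditions $p$ and $p_N$ have the same free variables in $N\times\omega$, so $r$ is a substitution for $p$. Moreover $\dom(p*r)\supseteq\dom q$ and $[p*r]\subseteq[p_N]\cap[r]=[q]$.
\end{proof}

\begin{lemma}\label{lem:cc}
The forcing $\Pb$ has the $\aleph_2$-chain condition.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be a maximal antichain. By $\ch$, there is $M\prec H(\theta)$ of size $\aleph_1$, closed under countable sequences, and containing $\Pb$, $\mathcal A$ and the maps $K$ and $E$. Then $N=M\cap\kappa$ is closed, and the conditions in $M$ are exactly those supported in $N$.

Any condition has an extension $p$ sealing $W_N$. Since $p_N\in M$, some $q\in M$ extends both $p_N$ and a member of $\mathcal A\cap M$. By Lemma~\ref{lem:amalgamation}(2), $p$ is compatible with $q$. Thus $\mathcal A\cap M$ is predense, and so $\mathcal A\subseteq M$.
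\end{proof}

\subsection{Splitting}

We can now reach goal (A). In $V[G]$, let $R_\gamma$ be the set of all $k$ such that $\sum_{j\leq k}z_G(\gamma,j)$ is odd.

\begin{lemma}\label{lem:splitting}
Let $\dot X$ be a name for an infinite subset of $\omega$. There is $N\subseteq\kappa$ of size at most $\aleph_1$ such that, for every $\gamma\in\kappa\setminus N$, it is forced that $R_\gamma$ splits $\dot X$.
\end{lemma}
\begin{proof}
For each $k$, fix a maximal antichain $\mathcal A_k$ of conditions deciding whether $k\in\dot X$. By Lemma~\ref{lem:cc}, some closed set $N$ of size at most $\aleph_1$ includes the supports of all their members. Fix $\gamma\notin N$, a condition $p$, a number $n$ and $i<2$. We look for $k>n$ and an extension of $p$ forcing $k\in\dot X$ and $R_\gamma(k)=i$.

We may assume that $p$ seals $W_N$ and $W_\gamma$. In particular, its bound variables in row $\gamma$ are bound to constants. Let $(\gamma,j)$ be free in $p$. Since $\dot X$ is infinite, there are $k>\max(n,j)$, a condition $q^*\in\mathcal A_k$ forcing $k\in\dot X$, and a common extension $q$ of $p$ and $q^*$. We may assume that $q$ seals $W_N$.

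By Lemma~\ref{lem:amalgamation}(1), $q_N$ extends both $p_N$ and $q^*$. By Lemma~\ref{lem:amalgamation}(2), there is a substitution $r$ supported in $N$ with $p*r\leq q_N$. Then $p*r$ forces $k\in\dot X$, and it coincides with $p$ on row $\gamma$. Among $(\gamma,0),\dots,(\gamma,k)$, at least one variable is free and the bound ones are constant. A suitable assignment of the free ones therefore forces $R_\gamma(k)=i$.
\end{proof}

\subsection{Reaping}

It remains to reach goal (B).

\begin{definition}
In $V[G]$, let $\Rcal$ be the family of all infinite sets of the form
$$
\{x_j:j\in\omega\text{ and }z_G\text{ extends }\eta_j\},
$$
where the sequence $(x_j,\eta_j)_{j\in\omega}$ belongs to $V$, each $x_j$ is an integer, and for some finite $c\subseteq\kappa$, each $\eta_j$ is a finite partial function from $c\times\omega$ to $2$.
\end{definition}

There are $\kappa$ choices for $c$, and by $\ch$ there are $\aleph_1$ sequences for each of them. Hence $|\Rcal|\leq\kappa$.

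\begin{lemma}\label{lem:reaping}
Let $\dot A$ be a name for a subset of $\omega$. Every condition $p$ has an extension forcing that $\dot A$ is constant on some member of $\Rcal$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:reading}, we may assume that $p$ forces $\dot A(x)=h_x(z_G)$ for all $x$, where the $h_x$ are terms in the free variables of $p$. Let $a$ be a non-empty countable set of rows containing all variables of these terms, and equip $a$ with a hierarchy given by Lemma~\ref{lem:hierarchy}.

We shall build a substitution $r$ for $p$, supported in $a$. To lighten the notation, renumber by $\omega$ the free variables of $p$ in each row of $a$, and thereby identify them with $a\times\omega$. This preserves rows, so it has no effect on the finiteness of leaks. Each $h_x$ is now a function on $\Omega=2^{a\times\omega}$.

\smallskip
\emph{Choice of the color and of the rows.}
Fix a non-principal ultrafilter $\Ucal$ on $\omega$, and for $z\in\Omega$ let $f(z)$ be the limit of $h_x(z)$ along $\Ucal$. For a partial function $t$ from $a$ to $\Sigma$, let $z+t$ be obtained from $z$ by flipping the entries $(\gamma,k)$ with $k\in t(\gamma)$. For finite $c\subseteq a$, let $0_c$ be the stem with domain $c$ and constant value $\emptyset$. For $i<2$, put
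$$
S_{c,i}=\bigl\{z\in\Omega:\{t\in\Sigma^a:f(z+t)=i\}\text{ is $(0_c,n)$-large for every }n\bigr\}.
$$
Given $z\in\Omega$, apply Theorem~\ref{thm:hl} to $t\mapsto f(z+t)$, obtaining $\sigma$ and $i$. Let $c=\dom\sigma$. Taking the symmetric difference with $\sigma$ on the coordinates in $c$ maps $(\sigma,n)$-large sets to $(0_c,n)$-large sets, so $z+\sigma\in S_{c,i}$.

Thus $\Omega$ is covered by countably many translates of the sets $S_{c,i}$. By the Baire category theorem, we can fix $c$, $i$ and a finite assignment $\rho$ such that every finite assignment extending $\rho$ extends to an element of $S_{c,i}$.

\smallskip
\emph{Construction of the substitution.}
We proceed in stages. At any time, finitely many variables have been \emph{used}. Each used variable is either \emph{reserved}, which means that it will never be bound, or is bound to a term in the reserved variables. Terms are never modified. Initially, no variable is reserved, and the variables of $\dom\rho$ are bound to the constants given by $\rho$. We maintain that all bound variables in $c\times\omega$ are bound to constants.

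The stages are grouped into rounds. A round begins by reserving one unused variable, in such a way that every row of $a$ is chosen in infinitely many rounds. Let $F$ be the resulting set of reserved variables. The round then consists of one stage for each assignment of $F\cap(c\times\omega)$. Number all the stages consecutively, and let $F_j$ and $\eta_j$ be the set of reserved variables and the assignment at stage $j$.

At stage $j$, choose $n\geq j$ so large that $c\subseteq a_n$ and that all used variables lie in $a_n\times n$. Choose $z\in S_{c,i}$ extending $\rho$, $\eta_j$, and the constants assigned so far in $c\times\omega$. Let $g$ be the map given by Lemma~\ref{lem:selector} for the $(0_c,n)$-large set $\{t:f(z+t)=i\}$. The domain of $g$ is finite and $\Ucal$ is non-principal, so there is an $x_j$, larger than all those chosen earlier, such that
\begin{equation}\label{eq:color}
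h_{x_j}(z+g(s))=i\qquad\text{for all }s\in\dom g.
\end{equation}

Each $y\in2^{F_j}$ determines, through the current terms, an assignment $\bar y$ of all the variables used so far. Define $s_y\in\dom g$ by $s_y(\gamma)=\emptyset$ for $\gamma\in c$, and
$$
s_y(\gamma)=\{k:(\gamma,k)\text{ is used and }\bar y(\gamma,k)\neq z(\gamma,k)\}\qquad\text{for }\gamma\in a_n\setminus c.
$$
Now bind each unused variable $v\in\var(h_{x_j})$ to the following term in the variables of $F_j$:
$$
y\longmapsto(z+g(s_y))(v).
$$
If $v$ lies in a row $\gamma\in a_n$, this term is the constant $z(v)$, because $g(s_y)(\gamma)=s_y(\gamma)$ contains only positions which were already used. In particular, the requirement on $c\times\omega$ is maintained. This ends stage $j$. Let $r$ be the system consisting of all the bindings made during the construction.

\smallskip
\emph{Claim 1}: $r$ is a substitution for $p$.
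Only free variables of $p$ occur in $r$, and every row of $a$ has infinitely many reserved variables. It remains to bound the leaks. For a node $u$, fix $j(u)$ such that $u$ is $n$-visible for all $n\geq j(u)$. All terms introduced before stage $j(u)$ have their variables in $F_{j(u)}$.

For a leaf $\gamma$, the variables of row $\gamma$ which are bound from stage $j(\gamma)$ on are bound to constants. Hence $L_r(W_\gamma)\subseteq F_{j(\gamma)}$.

For an arbitrary node $u$, we show by induction on the stages that every term attached to a variable of $e_u\times\omega$ depends only on $(e_u\times\omega)\cup F_{j(u)}$. Consider such a term introduced at a stage $j\geq j(u)$. By Lemma~\ref{lem:selector}(2), its value is determined by $s_y\uh e_u$, hence by the values of $\bar y$ on the used variables of $e_u\times\omega$. Each of these variables is either reserved, or bound to an earlier term to which the induction hypothesis applies.

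If $N$ is closed, then $N\cap a$ is the union of the cones of a finite set $U$ of nodes. Therefore $L_r(W_N)\subseteq\bigcup_{u\in U}F_{j(u)}$, which is finite. This proves Claim~1.

\smallskip
\emph{Claim 2}: if $w\in\Omega$ satisfies the equations of $r$ and extends $\eta_j$, then $h_{x_j}(w)=i$.
We use the notation of stage $j$, with $y=w\uh F_j$. On the variables already used when this stage begins, $w$ agrees with $\bar y$. So does $z+g(s_y)$: in the rows outside $c$ by the definition of $s_y$ and Lemma~\ref{lem:selector}(1), and in the rows of $c$ by the choice of $z$, since $y$ extends $\eta_j$. On the variables bound at stage $j$, the points $w$ and $z+g(s_y)$ agree by construction. They therefore agree on all of $\var(h_{x_j})$, and~\eqref{eq:color} proves Claim~2.

\smallskip
By Claim~1, $p*r$ is a condition extending $p$. Suppose that it belongs to $G$, and let $X=\{x_j:z_G\text{ extends }\eta_j\}$. Each round contributes one element to $X$, so $X$ is infinite and belongs to $\Rcal$. For each $j$, Claim~2 involves only finitely many equations, so it applies to $z_G$ in $V[G]$. Hence $A(x)=i$ for every $x\in X$.
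\end{proof}

We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:reading} and~\ref{lem:cc}, $\Pb$ is proper, $\omega^\omega$-bounding and $\aleph_2$-c.c. It therefore preserves cardinals, and since $\ch$ holds in $V$, it forces $\dd=\aleph_1$.

Let $\mu<\kappa$, and let $(\dot X_\xi)_{\xi<\mu}$ be names for infinite subsets of $\omega$. The union of the sets given for these names by Lemma~\ref{lem:splitting} has size at most $\mu\cdot\aleph_1<\kappa$. For any $\gamma$ outside this union, $R_\gamma$ splits every $X_\xi$. Thus $\rr\geq\kappa$ in $V[G]$. By Lemma~\ref{lem:reaping}, the family $\Rcal$ is reaping, so $\rr=\kappa$.

Finally, by Lemma~\ref{lem:reading}, every subset of $\omega$ in $V[G]$ is read from $z_G$ by a sequence of terms in $V$, and there are $(\kappa^{\aleph_0})^V$ such sequences. Conversely, $2^{\aleph_0}\geq\rr=\kappa$ in $V[G]$, whence $2^{\aleph_0}\geq\kappa^{\aleph_0}\geq(\kappa^{\aleph_0})^V$.
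\end{proof}

\end{document}
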